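\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rd}{{\,\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sca}{\mathfrak{a}}

\begin{document}

\title[Round Wells in Graphene]{Round Wells in Graphene Collapse First}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that among all electrostatic wells in graphene with a given
distribution of depths the symmetric decreasing one has the smallest
critical coupling constant. No smallness or smoothness is assumed.
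Equivalently, rearranging a weight can only increase the norm of the
Cauchy transform on the weighted $L^2$ space. The scattering length
increases as well, which proves a conjecture of Fleeman and Khavinson.
For gapped graphene we obtain a criterion against atomic collapse and
bounds on the eigenvalue moments up to the critical coupling.
\end{abstract}

\maketitle

\section{Introduction}

Electrons of low energy in graphene obey a two-dimensional Dirac
equation, and a sufficiently strong electrostatic well is supercritical
for them. Without a gap, a state of zero energy appears at the critical
coupling (Bardarson et al \cite{BTB}, Downing et al \cite{DSP}). With a
gap, the lowest bound state crosses it and dives into the lower
continuum (Pereira et al \cite{PKC}). This is called atomic collapse.
The same threshold limits the mathematical theory. Cuenin and Siedentop
\cite{CS}, who proved that dipoles have infinitely many bound states,
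construct the Hamiltonian for point charges below the critical value
$1/2$ and bound the eigenvalue moments for charges below $0.229$.

For a circular well the threshold is found from an ordinary differential
equation. One would like to know whether any other shape can be more
attractive. For Schr\"odinger operators the answer is no, by the
rearrangement inequalities of Riesz and of P\'olya and Szeg\H{o}
\cite{LL}. These do not apply to Dirac operators, whose resolvent kernel
has no sign, and optimal shapes are known only under particular
constraints. B\"ar's inequality \cite{Bar} gives the critical $L^2$ norm
in the massless case. Dolbeault et al \cite{DGPV} ask whether the optimal
potentials of given $L^p$ norm are radial. Esteban et al \cite{ELS}
conjectured that, in three dimensions, a point charge is the most
attractive charge distribution; Ammari and Qiu \cite{AQ1} recently proved
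this by a two-center estimate for Coulomb weights. For the related
Faber--Krahn problem, where the electron is confined by a boundary
condition, see Ammari and Qiu \cite{AQ2} and Duran et al \cite{DMS}.

In this paper we show that in graphene no other shape does better,
whatever the profile of the well. If $1/\kappa(W)$ is the critical
coupling of $W\geq0$ for the massless operator, then
\begin{equation}\label{main}
\kappa(W)\leq\kappa(W^*),
\end{equation}
where $W^*$ is the symmetric decreasing rearrangement
(Theorem~\ref{thm main}). The same inequality holds for the scattering
length (Theorem~\ref{thm scattering}). The number $\kappa(W)$ also decides
whether collapse is excluded for all values of the gap
(Theorem~\ref{thm collapse}), and it controls the clustering of the
eigenvalues (Theorem~\ref{thm clustering}).

The question has a history in complex analysis, since $2\kappa(W)$ is the
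norm of the Cauchy transform on $L^2(W\rd x)$. Anderson and Hinkkanen
\cite{AH} computed this norm for the indicator function of a disk.
Dostani\'c \cite{Dos} stated a formula for general domains from which the
optimality of the disk would follow, but Kalaj \cite{Kal} showed that the
formula fails. Inequality \eqref{main} gives the optimality for all
weights. The third order term of the scattering length yields an
inequality conjectured by Fleeman and Khavinson \cite{FK}
(Corollary~\ref{cor FK}).

We do not symmetrize the spinor. Instead we deform the well: its deepest
part is made shallower and wider, at the rate which keeps the round well
critical. Whether this helps a well of another shape depends only on the
\emph{free} Dirac equation, and the answer is an isoperimetric inequality
for the density of free solutions (Theorem~\ref{thm density}). Its proof
combines the level set method of Talenti \cite{Tal} with the identity
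behind the estimates of Hijazi \cite{Hij} and B\"ar \cite{Bar}. These
estimates discard a square which does not vanish for a round well. We
bound it from below by means of the stress tensor and Wirtinger's
inequality.

Our notation is as follows. We identify $x\in\R^2$ with $z=x_1+\I x_2$ and
write $\partial,\bar\partial$ for the Wirtinger derivatives. With the
Pauli matrices $\sigma=(\sigma_1,\sigma_2)$ and $\sigma_3$ we set
\[
T=-\I\sigma\cdot\nabla,\qquad D_0=T+m\sigma_3,\qquad R_0(E)=(D_0-E)^{-1}
\]
on $L^2(\R^2,\C^2)$. The operator $T^{-1}$ has the kernel
$\I\sigma\cdot(x-y)/(2\pi|x-y|^2)$. For $0\leq W\in L^{2,\infty}(\R^2)$ let
\[
K_W=W^{1/2}T^{-1}W^{1/2},\qquad\kappa(W)=\|K_W\|.
\]
By Riesz's inequality and the inequality of Herbst \cite{Her}, $K_W$ is
bounded and $W^{1/2}$ maps $H^{1/2}$ to $L^2$. Since $K_W$ anticommutes
with $\sigma_3$, the number $\kappa(W)$ is the top of its spectrum. It is
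invariant under $W\mapsto LW(L\,\cdot)$. If $W'\leq W$, then
$K_{W'}=\chi K_W\chi$ with $0\leq\chi\leq1$. Thus $\kappa$ is monotone,
and $W_l\uparrow W$ implies $K_{W_l}\to K_W$ strongly and
$\kappa(W_l)\to\kappa(W)$. By the Hardy--Littlewood--Sobolev inequality,
\begin{equation}\label{HLS}
|(F,T^{-1}F')|\leq C\|F\|_{4/3}\|F'\|_{4/3}.
\end{equation}
Hence $K_W$ is norm continuous in $W\in L^2$, and compact for such $W$.
Finally, $B_r$ is the disk of radius $r$ about the origin, $J_0,J_1$ are
the Bessel functions, $j$ is the first positive zero of $J_0$, and a dot
stands for $r\,{\rm d}/{\rm d}r$.

\section{Round wells}\label{sec round}

For $0<r\leq j$ define $\vartheta(r)\in(0,\pi/2]$ and $Y(r)$ by
\[
\tan\vartheta=\frac{J_1}{J_0},\qquad Y=2-\frac{\sin2\vartheta}{r}.
\]
From $J_0'=-J_1$ and $(rJ_1)'=rJ_0$ we get $\vartheta'=Y/2$. One also
checks that $Y(r)$ is the mean of $J_0^2+J_1^2$ over $B_r$ divided by its
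value on $\partial B_r$. Put
\[
y_0=Y-1,\qquad b_0=1-\cos2\vartheta.
\]
Then
\begin{equation}\label{radial system}
\dot y_0=(1+y_0)b_0-2y_0,\qquad\dot b_0=r^2(1-y_0^2),
\end{equation}
and $y_0=O(r^2)$, $b_0=r^2/2+O(r^4)$ as $r\to0$.

\begin{lemma}\label{lem Bessel}
The function $Y$ increases strictly from $1$ to $2$ on $(0,j]$. There is a
smooth function $\beta$ on $(0,j)$, with $\beta=O(r^4)$ at the origin,
such that
\begin{equation}\label{Riccati}
\dot\beta=(2-b_0)\beta+(1+y_0)\beta^2+2r^2y_0,\qquad
\beta\geq\frac{2r^2y_0^2}{b_0(1+y_0)}.
\end{equation}
\end{lemma}

\begin{proof}
Write $s=\sin2\vartheta$ and $c=\cos2\vartheta$. On $(0,j)$ we have $s>0$,
so $y_0<1$ and $0<b_0<2$. By \eqref{radial system}, $b_0\leq r^2/2$. As
$r^2(1-y_0)^2=s^2=b_0(2-b_0)$, this gives
\begin{equation}\label{b and y}
b_0\leq2y_0(2-y_0).
\end{equation}
In particular $y_0>0$. The factor $r^2(J_0^2+J_1^2)$ has logarithmic
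derivative $2-b_0$, and $\ddot y_0=(b_0-2)\dot y_0+(1+y_0)\dot b_0$ with
$\dot b_0>0$. Hence $r^2(J_0^2+J_1^2)\dot y_0$ increases from zero, and
$Y$ is strictly increasing.

Let $\omega=2\dot\vartheta=2r-s=r(1+y_0)$ and
\[
P=s-c\omega,\qquad Q=1+c+s\omega>0.
\]
Using $\dot s=c\omega$, $\dot c=-s\omega$ and $\dot\omega=\omega+P$ we find
\[
\dot P=s\omega^2-cP=P+2ry_0Q,\qquad\dot Q=c\omega^2+sP=b_0Q-\omega P.
\]
Therefore $\beta=rP/Q$ solves the equation in \eqref{Riccati}. It is
$O(r^4)$ because $P=O(r^3)$.

Denote the claimed lower bound by $\beta_1$ and the right hand side of the
equation by $G(\beta)$. By \eqref{radial system} and \eqref{b and y},
\begin{align*}
\frac{G(\beta_1)-\dot\beta_1}{\beta_1}
&=(2-b_0)+\frac2{1+y_0}+\frac{r^2(1+y_0^2)}{b_0}-\frac{b_0}{y_0}\\
&\geq0+(2-2y_0)+2-(4-2y_0)=0.
\end{align*}
Thus $d=\beta-\beta_1$ satisfies
$\dot d\geq[2-b_0+(1+y_0)(\beta+\beta_1)]d$. The bracket is $2+O(r^2)$ and
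$d/r^2\to0$ at the origin, so $d\geq0$.
\end{proof}

A \emph{round step well} is a function $U$ which equals $w_i$ for
$r_{i-1}\leq|x|<r_i$, $i=1,\dots,n$, and vanishes for $|x|\geq r_n$. Here
$0=r_0<\dots<r_n$ and $w_1>\dots>w_n>w_{n+1}=0$. Let
\[
f'=-Ug,\qquad(rg)'=rUf,\qquad f(0)=1,\quad g(0)=0.
\]
Then $\psi=(f,\I gz/|z|)^T$ solves $T\psi=U\psi$. The polar angle $\theta$
of $(f,g)$ equals $\vartheta(w_1r)$ near the origin and satisfies
\begin{equation}\label{Pruefer}
\theta'=U-\frac{\sin2\theta}{2r}.
\end{equation}
Inside the well $\theta$ can pass $0$ and $\pi/2$ only upwards. If $U$ is
replaced by $\gamma U$, then $\theta(r_n)$ is continuous and strictly
increasing in $\gamma$, tends to zero with $\gamma$, and exceeds $\pi/2$
for large $\gamma$. Let $\gamma(U)$ be the value for which
$\theta(r_n)=\pi/2$. At this coupling $f=0$ and $g={\rm const}/r$ outside
the well. By Liouville's theorem $\psi=\gamma(U)T^{-1}U\psi$, and so
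\begin{equation}\label{lower}
\kappa(U)\geq1/\gamma(U).
\end{equation}

Suppose now that $\gamma(U)\geq1$, so that $0<\theta\leq\pi/2$ on
$(0,\infty)$. For $r\geq r_1$ define the depth $h(r)\in(0,j/r]$ and the
\emph{flattened well} $U_r$ by
\[
\vartheta(rh(r))=\theta(r),\qquad
U_r=h(r)\one_{B_r}+U\one_{\R^2\setminus B_r}.
\]
Then $U_{r_1}=U$, and the angles of $U_r$ and $U$ agree outside $B_r$.
Differentiating the definition of $h$ gives
\begin{equation}\label{h}
-h'(r)\,Y(rh)\,\pi r^2=2\pi r\,(h-U(r)).
\end{equation}
On each step this is a linear homogeneous equation for $h-w_i$. Since
$h(r_1)=w_1$, it follows that $h(r)>U(r)$ for all $r\geq r_1$. Hence $h$
decreases and each $U_r$ is a round step well.

\section{The density of free solutions}

The following inequality becomes an equality for the radial solution on a
disk. Nothing is assumed about the shape or the topology of the domain.

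\begin{theorem}\label{thm density}
Let $\psi:\R^2\to\C^2$ be continuous, and let $\rho=|\psi|^2$ have a limit
$\rho_\infty\leq M$ at infinity. Assume that $T\psi=k\psi$ in the open set
$\{\rho>M\}$, and that this set has area at most $\pi R^2$, where
$0<kR\leq j$. Then
\[
\int_{\{\rho>M\}}\rho\rd x\leq Y(kR)\,M\,|\{\rho>M\}|.
\]
\end{theorem}

\begin{proof}
By scaling we may take $k=1$. We may also assume that $\{\rho>M\}$ is not
empty.

\underline{Step 1:} We derive two pointwise identities. With
$\psi=(u,\I v)^T$ the equation reads $2\bar\partial u=-v$,
$2\partial v=u$. Hence $\Delta u=-u$ and $\Delta v=-v$. Set
\[
u_1=2\partial u,\qquad v_1=2\bar\partial v,\qquad N=v\bar u_1-\bar uv_1.
\]
Then
\[
2\bar\partial\rho=u\bar u_1+\bar vv_1=2\partial N,\qquad
\Delta\rho=|u_1|^2+|v_1|^2-\rho.
\]
Lagrange's identity gives $|\nabla\rho|^2+|N|^2=\rho(|u_1|^2+|v_1|^2)$.
Therefore
\begin{equation}\label{identities}
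-\Delta\log\rho=1-\frac{|N|^2}{\rho^2},\qquad\partial N=\bar\partial\rho.
\end{equation}
The second identity is the conservation law for the stress tensor, whose
trace-free part is represented by $N$.

\underline{Step 2:} We pass to level sets. For $M<t<\max\rho$ the set
$\Omega_t=\{\rho>t\}$ has compact closure in $\{\rho>M\}$. There $\rho$ is
real analytic and not constant on any component. Thus its level sets are
null sets, and it has only finitely many critical values in
$[t,\max\rho]$, see \cite{SS}. Define $r$, $y$ and $b$ by
\[
|\Omega_t|=\pi r^2,\qquad\int_{\Omega_t}\rho\rd x=(1+y)\pi r^2t,\qquad
b=-\frac1{2\pi}\int_{\Omega_t}\Delta\log\rho\rd x.
\]
We have $r<R\leq j$ and $y\geq0$. The radius $r$ is a continuous and
strictly decreasing function of $t$, and we use it as the independent
variable. Then $y$ and $b$ are continuous, piecewise smooth, and tend to
zero as $r\to0$.

For a regular value $t$ let
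\[
\Phi=\int_{\partial\Omega_t}|\nabla\rho|\rd\ell=2\pi tb,\qquad
A=\int_{\partial\Omega_t}\frac{\rd\ell}{|\nabla\rho|},\qquad
\lambda=\frac{4\pi^2r^2}{\Phi A}.
\]
By the Cauchy--Schwarz and the isoperimetric inequality,
$0<\lambda\leq1$. The coarea formula gives
$\dot t=-2\pi r^2/A=-\lambda bt$ and, with \eqref{identities},
\begin{equation}\label{evolution}
\dot y=(1+y)\lambda b-2y,\qquad
\dot b=r^2\left(1-\frac1{t^2A}\int_{\partial\Omega_t}
\frac{|N|^2}{|\nabla\rho|}\rd\ell\right).
\end{equation}

\underline{Step 3:} We claim that
\begin{equation}\label{b inequality}
\dot b\leq r^2(1-\lambda^2y^2).
\end{equation}
Let $O$ be a component of $\Omega_t$, and let $\Phi_O$ and $A_O$ be its
contributions to $\Phi$ and $A$. We first show that
\begin{equation}\label{Wirtinger}
\min_{c\in\C}\int_{\partial O}|z-c|^2|\nabla\rho|\rd\ell
\leq\left(\frac{\Phi_O}{2\pi}\right)^2A_O.
\end{equation}
If $\partial O$ is a single curve, parametrize it by the measure
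$|\nabla\rho|\rd\ell$. The period is $\Phi_O$ and $\int|z'|^2=A_O$, so
\eqref{Wirtinger} is Wirtinger's inequality. If $O$ has holes, move an
inner boundary curve horizontally, together with its measure. The left
hand side is a convex function of the displacement. Hence we can move the
curve, to the left or to the right, until it touches the outer curve
without decreasing the left hand side. We do this for each inner curve in
turn. The resulting union can be traversed as one closed Lipschitz curve,
with the same $\Phi_O$ and $A_O$, and Wirtinger's inequality applies
again.

Let $c_O$ be the minimizing point in \eqref{Wirtinger}. By
\eqref{identities} the form $N\rd\bar z+(\rho-t)\rd z$ is closed. We
multiply it by $\bar z-\bar c_O$ and use Stokes' theorem. Since $\rho=t$
on the boundary,
\[
\sum_O\int_{\partial O}(\bar z-\bar c_O)N\rd\bar z
=2\I\int_{\Omega_t}(\rho-t)\rd x=2\I\pi r^2ty.
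\]
The Cauchy--Schwarz inequality, \eqref{Wirtinger} and
$\sum_O\Phi_O^2A_O\leq\Phi^2A$ now give
\[
(2\pi r^2ty)^2\leq\left(\frac{\Phi}{2\pi}\right)^2A
\int_{\partial\Omega_t}\frac{|N|^2}{|\nabla\rho|}\rd\ell.
\]
Inserting this into \eqref{evolution} proves \eqref{b inequality}.

\underline{Step 4:} We compare with \eqref{radial system}, which is the
case of equality with $\lambda=1$. With $\beta\geq0$ from
Lemma~\ref{lem Bessel} set
\[
\xi=y_0-y,\qquad\eta=\beta\xi-(b-b_0).
\]
From \eqref{radial system} and \eqref{evolution} we obtain
\begin{equation}\label{xi}
\dot\xi=[b_0-2-\lambda\beta(1+y)]\xi+\lambda(1+y)\eta+(1-\lambda)(1+y)b_0,
\end{equation}
and from \eqref{b inequality}
\[
\dot b-\dot b_0\leq r^2(y_0^2-\lambda^2y^2)\leq2r^2y_0(y_0-\lambda y)
=2r^2y_0\bigl(\xi+(1-\lambda)y\bigr).
\]
Together with the equation for $\beta$ these give
\[
\dot\eta\geq\beta^2[\xi+(1-\lambda)(1+y)]\xi+\lambda\beta(1+y)\eta
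+(1-\lambda)[\beta b_0(1+y)-2r^2y_0y].
\]
By the lower bound in \eqref{Riccati}, the last bracket is at least
$2r^2y_0\xi/(1+y_0)$. Dropping $\beta^2\xi^2$ we arrive at
\begin{equation}\label{eta}
\dot\eta\geq(1-\lambda)\left[\beta^2(1+y)+\frac{2r^2y_0}{1+y_0}\right]\xi
+\lambda\beta(1+y)\eta.
\end{equation}
The last term in \eqref{xi}, the coefficient of $\eta$ in \eqref{xi}, and
the coefficient of $\xi$ in \eqref{eta} are nonnegative. Consider
$\Psi=r\xi_-+\eta_-$, where the index denotes the negative part. Fix an
attained radius $r'$. On $(0,r']$ the function $y$ is bounded, and $b_0$
and both coefficients in \eqref{eta} are $O(r^2)$. Hence
$\dot\Psi\leq Cr\Psi$ almost everywhere on this interval. Since $\Psi\to0$
at the origin, Gronwall's lemma gives $\Psi=0$.

Thus $1+y\leq Y(r)\leq Y(R)$, that is,
$\int_{\Omega_t}\rho\leq Y(R)\,t\,|\Omega_t|$. The theorem follows as
$t\downarrow M$.
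\end{proof}

\section{Optimality of round wells}

\begin{theorem}\label{thm main}
Let $0\leq W\in L^{2,\infty}(\R^2)$. Then $\kappa(W)\leq\kappa(W^*)$. For a
round step well, $\kappa(U)=1/\gamma(U)$.
\end{theorem}

\begin{proof}
Let $U$ be a round step well with $\gamma(U)\geq1$, and let $h$ and $U_r$
be as in Section~\ref{sec round}. For $r\geq r_1$ put
\[
\cW_r=\{W\geq0:W^*=U_r\},\qquad\mu(r)=\sup_{W\in\cW_r}\kappa(W).
\]
By \eqref{HLS}, $\mu$ is locally bounded. Let $r_{n+1}>r_n$ be arbitrary
and fix $i\in\{2,\dots,n+1\}$.

\underline{Step 1:} We flatten a well of arbitrary shape. Let
$r\in[r_{i-1},r_i)$, $W\in\cW_r$ and $h=h(r)$. The set $\Omega=\{W=h\}$ has
area $\pi r^2$. Let $\psi$ be a continuous solution of $T\psi=kW\psi$ with
$0<k\leq1$, such that $\rho=|\psi|^2$ has a finite limit at infinity. We
claim that for every $\varepsilon>0$ and all small $\tau>0$ there is
$W_\tau\in\cW_{r+\tau}$ with $\|W_\tau-W\|_1\leq C_0\tau$ and
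\begin{equation}\label{gain}
\liminf_{\tau\downarrow0}\frac1\tau\int(W_\tau-W)\rho\rd x
\geq|h'|\left(\frac{Y(rh)}{Y(krh)}-1\right)\int_\Omega\rho\rd x-\varepsilon.
\end{equation}
Here $h'$ is the right derivative, and $C_0$ depends only on $U$ and
$r_i$. The first term on the right is nonnegative by
Lemma~\ref{lem Bessel}.

Let $M$ be the essential supremum of $\rho$ on $\R^2\setminus\Omega$. Up to
a null set, $\{\rho>M\}$ is contained in $\Omega$, so $T\psi=kh\psi$ there.
Since $krh\leq j$ and $Y\geq1$, Theorem~\ref{thm density} gives
\begin{equation}\label{plateau}
\int_\Omega\rho\rd x\leq Y(krh)\,\pi r^2M.
\end{equation}
Let $\varepsilon'=\varepsilon/(2\pi rh)$. For some $l\in\{i,\dots,n+1\}$
the set $\{W=w_l,\ \rho>M-\varepsilon'\}$ has positive area. Choose a
subset $X$ of it with area $\pi(r+\tau)^2-\pi r^2$. If $l>i$, choose also
$X'\subset\{W=w_i\}$ with the same area; otherwise let $X'$ be empty. Set
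\[
W_\tau=h(r+\tau)\text{ on }\Omega\cup X,\qquad W_\tau=w_l\text{ on }X',
\qquad W_\tau=W\text{ elsewhere}.
\]
Then $W_\tau\in\cW_{r+\tau}$, and the $L^1$ bound is clear. We have
$\rho>M-\varepsilon'$ on $X$ and $\rho\leq M$ almost everywhere on $X'$.
Hence the left hand side of \eqref{gain} is at least
\begin{multline*}
h'\int_\Omega\rho\rd x+2\pi r\,[(h-w_l)(M-\varepsilon')-(w_i-w_l)M]\\
\geq h'\int_\Omega\rho\rd x+2\pi r(h-w_i)M-\varepsilon.
\end{multline*}
Now \eqref{gain} follows from \eqref{h} and \eqref{plateau}.

\underline{Step 2:} We compute the change of $\kappa$. Let $W$ be as above
with $\kappa=\kappa(W)\geq1$. Since $K_W$ is compact, there is $\phi\neq0$
with $K_W\phi=\kappa\phi$. Put $\psi=\kappa^{-1}T^{-1}W^{1/2}\phi$, so that
$\phi=W^{1/2}\psi$ and $\kappa\psi=T^{-1}W\psi$. The well is bounded and
vanishes outside a set of finite area. The Hardy--Littlewood--Sobolev
inequality therefore gives $\psi\in L^3$, whence
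$W\psi\in L^{3/2}\cap L^3$. The kernel of $T^{-1}$ lies in $L^{3/2}+L^3$.
So $\psi$ is continuous and vanishes at infinity, and Step~1 applies with
$k=1/\kappa$.

We test $K_{W_\tau}$ with $W_\tau^{1/2}\psi$. Writing $Z=W_\tau-W$, we get
\[
\kappa(W_\tau)\geq
\frac{\kappa\int W\rho+2\kappa\int Z\rho+(Z\psi,T^{-1}Z\psi)}
{\int W\rho+\int Z\rho}.
\]
By \eqref{HLS} the last term of the numerator is $O(\tau^{3/2})$. Thus,
for every $\varepsilon>0$, the wells $W_\tau$ can be chosen such that
\begin{equation}\label{derivative}
\liminf_{\tau\downarrow0}\frac1\tau\log\frac{\kappa(W_\tau)}{\kappa(W)}
\geq|h'|\left(\frac{Y(rh)}{Y(rh/\kappa)}-1\right)
\frac{\int_\Omega\rho}{\int W\rho}-\varepsilon\geq-\varepsilon.
\end{equation}

\underline{Step 3:} We integrate this inequality. The set
\[
\cX=\{(r,W):r_{i-1}\leq r\leq r_i,\ W\in\cW_r\}
\]
is complete in the metric $d=|r-r'|+\|W-W'\|_1$, because rearrangement is
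a contraction in $L^1$. The wells are uniformly bounded, so $\kappa$ is
continuous on $\cX$. We use the principle of Ekeland \cite{Eke}: if $F$ is
continuous and bounded above on a complete metric space, then for every
point $p_0$ and every $\varepsilon>0$ there is a point $p$ with
$F(p)\geq F(p_0)$ and $F\leq F(p)+\varepsilon d(\cdot,p)$ everywhere. We
take
\[
F(r,W)=\log\kappa(W)-c(r-r_{i-1}),\qquad p_0=(r_{i-1},W_0),
\]
where $\kappa(W_0)>1$ and $c\in\R$. The point $p=(r,W)$ then satisfies
\begin{equation}\label{Ekeland}
\kappa(W)\geq\e^{c(r-r_{i-1})}\kappa(W_0).
\end{equation}
If $r<r_i$, the left hand side of \eqref{derivative} is at most
$c+(1+C_0)\varepsilon$.

Let $c<0$ be so close to zero that \eqref{Ekeland} implies $\kappa(W)>1$.
For small $\varepsilon$ the case $r<r_i$ contradicts \eqref{derivative}.
Hence $r=r_i$. Letting $c\uparrow0$ we conclude that $\mu(r_{i-1})>1$
implies $\mu(r_i)\geq\mu(r_{i-1})$.

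\underline{Step 4:} Let $\gamma(U)=1$ and suppose that $\mu(r_1)>1$. By
Step~3, $\mu(r_n)>1$. For $r\geq r_n$ we have $\theta=\pi/2$ and
$U_r=(j/r)\one_{B_r}$. These wells are dilates of each other, so $\mu$ is
constant on $[r_n,\infty)$.

We repeat Step~3 with $i=n+1$ and $r_{n+1}=2r_n$. Fix
$\kappa_0\in(1,\mu(r_n))$, let $\kappa(W_0)\geq\kappa_0$, and choose
\[
c=\frac1{4r_n}\left(\frac2{Y(j/\kappa_0)}-1\right)>0.
\]
By \eqref{Ekeland}, $\kappa(W)\geq\kappa_0$. Moreover $|h'|=h/r$ and
$\int W\rho=h\int_\Omega\rho$. Thus the middle expression in
\eqref{derivative} is at least $2c-\varepsilon$. For small $\varepsilon$ it
follows again that $r=r_{n+1}$. Taking the supremum over $W_0$ gives
$\mu(2r_n)\geq\e^{cr_n}\mu(r_n)$, a contradiction.

So $\mu(r_1)\leq1$. By homogeneity and \eqref{lower} we have shown that
\[
\kappa(W)\leq1/\gamma(W^*)=\kappa(W^*)
\]
whenever $W^*$ is a round step well. A general $W$ is the increasing limit
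of the functions $W_l=\min\{l,2^{-l}\lfloor2^lW\rfloor\}$, which are of this
kind or zero. Since $\kappa(W_l)\leq\kappa(W_l^*)\leq\kappa(W^*)$, the
theorem follows.
\end{proof}

\begin{remark}
Let $\mathcal CF(z)=\pi^{-1}\int F(w)(z-w)^{-1}\rd^2w$ be the Cauchy
transform. The upper right entry of $T^{-1}$ is $\I\mathcal C/2$, so
$F\mapsto\mathcal C(WF)$ has norm $2\kappa(W)$ on $L^2(W\rd x)$. Since
$u=\mathcal C\bar\partial u$, the theorem yields the inequality of
P\'olya--Szeg\H{o} type
\[
\int W|u|^2\rd x\leq\kappa(W^*)^2\int\frac{|2\bar\partial u|^2}{W}\rd x,
\qquad u\in C_0^\infty(\R^2).
\]
\end{remark}

\section{The scattering length}

Let $0\leq W\in L^1\cap L^\infty$ with $\kappa(W)<1$, and let $e=(1,0)^T$.
We define the scattering length $\sca(W)$ by
\[
2\pi\sca(W)=\bigl(W^{1/2}e,(1-K_W)^{-1}W^{1/2}e\bigr).
\]

\begin{theorem}\label{thm scattering}
If $0\leq W\in L^1\cap L^\infty$ and $\kappa(W^*)<1$, then
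$\sca(W)\leq\sca(W^*)$.
\end{theorem}

\begin{proof}
If $W_l\uparrow W$, then $W_l^*\uparrow W^*$ almost everywhere, and both
scattering lengths converge. We may therefore assume that $U=W^*$ is a
round step well. Then $\gamma(U)>1$, so $\theta<\pi/2$ everywhere. By
Theorem~\ref{thm main}, $\kappa\leq\kappa(U_r)<1$ on $\cW_r$. Hence $\sca$
is continuous and bounded on each of the spaces $\cX$.

For $W\in\cW_r$ let
$\psi=e+T^{-1}W^{1/2}(1-K_W)^{-1}W^{1/2}e$, so that $\psi=e+T^{-1}W\psi$.
As in Step~2 above, $\psi$ is continuous and tends to $e$ at infinity. We
apply Step~1 with $k=1$ and insert $\phi=W_\tau^{1/2}\psi$ into
\[
2\pi\sca(W_\tau)\geq2\re(\phi,W_\tau^{1/2}e)-(\phi,(1-K_{W_\tau})\phi).
\]
With $Z=W_\tau-W$ this gives
\[
2\pi\sca(W_\tau)\geq2\pi\sca(W)+\int Z\rho\rd x+(Z\psi,T^{-1}Z\psi).
\]
By \eqref{gain} and \eqref{HLS}, the lower right derivative of
$\sca(W_\tau)$ at $\tau=0$ is at least $-\varepsilon$. Step~3, with $\sca$
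in place of $\log\kappa$, now shows that
$\sup_{\cW_{r_1}}\sca\leq\sup_{\cW_r}\sca$ for every $r>r_n$.

For the well $U$ itself, $\psi=(f,\I gz/|z|)^T/f(r_n)$. Hence
$2\pi\sca(U)=\int Uf/f(r_n)$, which means that $\tan\theta(r)=\sca(U)/r$
for $r\geq r_n$. Since $\vartheta'(0)=1/2$, we get $r^2h(r)\to2\sca(U)$ as
$r\to\infty$. On $\cW_r$ we have $\kappa\leq rh/j$, and so
\[
2\pi\sup_{\cW_r}\sca\leq\frac{\pi r^2h}{1-rh/j}\longrightarrow2\pi\sca(U).
\qedhere
\]
\end{proof}

The second inequality below was conjectured by Fleeman and Khavinson
\cite[Sect.~5]{FK}. It is an equality for disks.

\begin{corollary}\label{cor FK}
For $0\leq W\in L^1\cap L^\infty$ and for every set $\Omega$ of finite area,
\[
\int W|\mathcal CW|^2\rd x\leq\int W^*|\mathcal CW^*|^2\rd x,\qquad
\|\mathcal C\one_\Omega\|_{L^2(\Omega)}\leq\frac{|\Omega|}{\sqrt{2\pi}}.
\]
\end{corollary}

\begin{proof}
Since $T^{-1}$ is off-diagonal, the Neumann series gives
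\[
2\pi\sca(\gamma W)=\gamma\int W\rd x
+\frac{\gamma^3}4\int W|\mathcal CW|^2\rd x+O(\gamma^5).
\]
The first term is the same for $W$ and $W^*$, so the first inequality
follows as $\gamma\downarrow0$. For the second one use
$\mathcal C\one_{B_r}=\bar z$ on $B_r$.
\end{proof}

\section{Collapse and clustering of eigenvalues in the gap}

Now let $m>0$. With $p=-\I\nabla$ and $k^2=m^2-E^2$ we have
\begin{equation}\label{resolvent}
R_0(E)-T^{-1}=\frac{m\sigma_3+E}{p^2+k^2}-\frac{k^2\,T^{-1}}{p^2+k^2}.
\end{equation}
Let $1<q<2$ and $k>0$. The Kato--Seiler--Simon inequality
\cite[Thm.~4.1]{Sim} gives the Schatten norm bounds
\begin{equation}\label{KSS}
\begin{split}
\bigl\|W^{1/2}(p^2+k^2)^{-1}W^{1/2}\bigr\|_{\mathfrak S_q}^q
&\leq C_qk^{2-2q}\|W\|_q^q,\\
\bigl\|W^{1/2}k^2T^{-1}(p^2+k^2)^{-1}W^{1/2}\bigr\|_{\mathfrak S_q}^q
&\leq C_qk^{2-q}\|W\|_q^q.
\end{split}
\end{equation}

We say that a bounded well $W\geq0$ of compact support \emph{collapses} at
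mass $m$ if every $E\in(-m,m)$ is an eigenvalue of $D_0-tW$ for some
$t\in(0,1)$.

\begin{theorem}\label{thm collapse}
If $\kappa(W)<1$, then $W$ does not collapse at any mass. If
$\kappa(W)>1$, then it collapses at all sufficiently small masses. In
particular, if $W$ collapses at some mass and $\gamma>1$, then
$\gamma W^*$ collapses at all sufficiently small masses.
\end{theorem}

\begin{proof}
By the Birman--Schwinger principle, $W$ collapses if and only if the
largest eigenvalue of $W^{1/2}R_0(E)W^{1/2}$ exceeds $1$ for all
$E\in(-m,m)$. Since $m\sigma_3+E\leq m+E$, it follows from
\eqref{resolvent} and \eqref{KSS} that this eigenvalue is at most
$\kappa(W)+o(1)$ as $E\downarrow-m$. This proves the first claim.

Complex conjugation followed by $\sigma_2$ commutes with $K_W$ and has
square $-1$. Hence the eigenvalue $\kappa(W)$ is at least double. We can
thus pick a normalized eigenfunction $\phi$ for which the lower component
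$F_2$ of $W^{1/2}\phi$ has integral zero. Then $|p|^{-1}F_2\in L^2$, and
\[
(\phi,W^{1/2}R_0(E)W^{1/2}\phi)
\geq\kappa(W)-2m\||p|^{-1}F_2\|_2^2-Cm^{2/q-1}
\]
for all $E\in(-m,m)$. This proves the second claim. The third follows from
the first two and Theorem~\ref{thm main}.
\end{proof}

In the next theorem the potential may be singular and may change sign. Its
positive and negative parts $V_\pm$ are restricted separately.

\begin{theorem}\label{thm clustering}
Let $V\in L^{2,\infty}(\R^2)$ be real, with $\kappa(V_\pm^*)\leq\kappa<1$.
Then $D_0+V$ is self-adjoint on
$\{\psi\in H^{1/2}:(D_0+V)\psi\in L^2\}$. Its spectrum in $(-m,m)$ is
discrete, and for every $\delta>0$ the eigenvalues satisfy
\[
\sum_n(m-|E_n|)^\delta\leq\frac{C_\delta\,m}{(1-\kappa)^2}
\int_{\R^2}|V|^{1+\delta}\rd x.
\]
\end{theorem}

\begin{proof}
Fix $1<q<\min\{2,1+\delta\}$. By Theorem~\ref{thm main}, every well below
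$V_+$ or below $V_-$ has $\|K_W\|\leq\kappa$.

\underline{Step 1:} We construct the resolvent as in Nenciu \cite{Nen} and
\cite{CS}. Let $V_1=V\one_{\{|V|>L\}}$ and $G=|V_1|^{1/2}$. Let $J=1$ where
$V\geq0$ and $J=-1$ elsewhere. If $\phi_\pm$ are the restrictions of $\phi$
to these two sets, then
\begin{equation}\label{accretive}
\begin{split}
\re(J\phi,(J+K_{|V_1|})\phi)
&=\|\phi\|^2+(\phi_+,K_{|V_1|}\phi_+)-(\phi_-,K_{|V_1|}\phi_-)\\
&\geq(1-\kappa)\|\phi\|^2.
\end{split}
\end{equation}
As $L\to\infty$ we have $\|V_1\|_q\to0$. So, by \eqref{resolvent} and
\eqref{KSS}, we can fix $L$ such that the same lower bound, with half the
constant, holds for $J+GR_0(\pm\I)G$. This operator is then invertible.
With $R_0=R_0(\pm\I)$, the operator
\[
R_0-R_0G(J+GR_0G)^{-1}GR_0
\]
is the inverse of $D_0+V_1\mp\I:H^{1/2}\to H^{-1/2}$. Hence $D_0+V_1$ is
self-adjoint on the stated domain, and so is its bounded perturbation
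$D_0+V$.

The same formula applies, with uniform bounds, to the truncations
$V\one_{\{|V|\leq l,\,|x|\leq l\}}$. It shows that the truncated operators
converge to $D_0+V$ in the strong resolvent sense. The dimension of the
spectral subspace of an open interval is lower semicontinuous under this
convergence. It therefore suffices to prove \eqref{count} below for bounded
$V$ of compact support.

\underline{Step 2:} For such $V$ and $0<E<m$, let $P_-$ be the spectral
projection of $V_-^{1/2}R_0(E)V_-^{1/2}$ onto $[1,\infty)$, and let $P_+$ be
that of $V_+^{1/2}R_0(-E)V_+^{1/2}$ onto $(-\infty,-1]$. Then $D_0+V$ has at
most $\operatorname{rank}P_++\operatorname{rank}P_-$ eigenvalues in
$(-E,E)$. This is the decoupling bound of Frank and Simon
\cite[Thm.~1.4]{FS}. As they state it for semibounded operators, we give a
proof.

Put $G_\pm=(1-P_\pm)V_\pm^{1/2}$. Since $R_0$ is increasing in the gap, for
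$|E'|\leq E$ the operators $1\pm G_\pm R_0(E')G_\pm^*$ are bounded below by
a positive constant. As in \eqref{accretive}, the Birman--Schwinger matrix
of $D_0+G_+^*G_+-G_-^*G_-$ at $E'$ is then invertible. So this operator has
no spectrum in $[-E,E]$. It differs from $D_0+V$ by an operator of rank at
most $\operatorname{rank}P_++\operatorname{rank}P_-$, which proves the bound.

By \eqref{resolvent}, \eqref{KSS} and $\|K_{V_\pm}\|\leq\kappa$ we have
\[
\operatorname{rank}P_\pm\leq C_q(1-\kappa)^{-q}m^qk^{2-2q}\|V_\pm\|_q^q.
\]

\underline{Step 3:} Let $0<t<m$, and let $n(t)$ be the dimension of the
spectral subspace of $D_0+V$ for $(-m+t,m-t)$. The potential
$J(|V|-t/2)_+$ differs from $V$ by at most $t/2$. We apply Step~2 to it,
with $E=m-t/2$. Since $k^2\geq mt/2$, we obtain
\begin{equation}\label{count}
n(t)\leq C_q(1-\kappa)^{-q}\,m\,t^{1-q}\int_{\R^2}(|V|-t/2)_+^q\rd x.
\end{equation}
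The right hand side is finite for every $V\in L^{2,\infty}$. To finish the
proof, insert it into
$\sum_n(m-|E_n|)^\delta=\delta\int_0^mt^{\delta-1}n(t)\rd t$ and integrate
over $t$ first, using $\delta>q-1$.
\end{proof}

\begin{remark}
Theorem~\ref{thm collapse} identifies the threshold which is uniform in the
gap. We do not prove that rearrangement lowers the ground state energy at a
fixed mass $m>0$, and we do not settle the question of Dolbeault et al
\cite{DGPV}. The flattening of the well makes sense in that setting too.
What is missing is Theorem~\ref{thm density} for the densities
$|u|^2+c|v|^2$ with $0<c<1$.
\end{remark}

\section{General charge distributions}

Theorem~\ref{thm main} reduces bounds on the critical coupling to estimates
for the single equation \eqref{Pruefer}. We give three examples. The second
one is B\"ar's inequality \cite{Bar} in its planar form.

\begin{proposition}\label{prop examples}
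For $0\leq W\in L^{2,\infty}(\R^2)$ and for every set $\Omega$ of finite area,
\[
\kappa(W)\leq\sup_{0<|X|<\infty}\frac{\int_XW\rd x}{\sqrt{\pi|X|}},\qquad
\kappa(W)\leq\frac{\|W\|_2}{\sqrt{4\pi}},\qquad
\kappa(\one_\Omega)\leq\frac1j\sqrt{\frac{|\Omega|}\pi}.
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{thm main} and monotone approximation, it suffices to prove
the first two bounds for a round step well $U$ with $\gamma(U)=1$. Let $R$
be the first radius at which $\theta=\pi/4$. By \eqref{Pruefer} we have
$(r\tan\theta)'=rU(1+\tan^2\theta)$. Hence $R\leq2\int_0^RrU\rd r$, that
is, $\int_{B_R}U\geq\sqrt{\pi|B_R|}$. Next, \eqref{Pruefer} implies
$rU^2\geq2\theta'\sin2\theta$, and integration gives $\|U\|_2^2\geq4\pi$.
The last bound follows from $\gamma(\one_{B_r})=j/r$.
\end{proof}

Let $\nu=\nu_+-\nu_-$ be a finite signed measure on $\R^3$, and let
\[
V(x)=\int_{\R^3}\frac{\rd\nu(y)}{|x-y|}
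\]
be its potential, restricted to the plane $x_3=0$.

\begin{theorem}
If $\nu_\pm(\R^3)<1/2$, then the conclusions of
Theorem~\ref{thm clustering} hold with $\kappa=2\max_\pm\nu_\pm(\R^3)$. If,
in addition, $\nu$ has compact support and total charge zero, then
$\sum_n(m-|E_n|)^\delta<\infty$ for all $\delta>0$.
\end{theorem}

\begin{proof}
For every planar set $X$ and every $y\in\R^3$ we have
$\int_X|x-y|^{-1}\rd x\leq2\sqrt{\pi|X|}$. Hence $V\in L^{2,\infty}$, and
Proposition~\ref{prop examples} gives
$\kappa(V_\pm^*)\leq2\nu_\pm(\R^3)$. In the neutral case
$V(x)=O(|x|^{-2})$ at infinity, so $V\in L^{1+\delta}$ for $0<\delta<1$.
Larger $\delta$ follow from $m-|E_n|\leq m$.
\end{proof}

For the dipole $\nu=\gamma(\delta_{x_0}-\delta_{-x_0})$ this extends the
finiteness of all eigenvalue moments in \cite[Thm.~4.1]{CS} from
$\gamma<0.229$ to the whole range $\gamma<1/2$ for which the Hamiltonian is
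constructed there.

\end{document}
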